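\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}

\begin{document}

\title{Linear forms in the differentials of torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $k$. Fontaine pulls back an invariant form $\omega$ along a torsion point $t$ to obtain an arithmetic differential $t^*\omega\in\Omega_{\Zb/O_k}$. We prove an analogue of the theorems of W\"ustholz and Masser--W\"ustholz for these differentials. Every linear relation among them with algebraic coefficients, exact or approximate, comes from an endomorphism of $A$ that kills $t$. The logarithmic size of the endomorphism is bounded linearly in the height and the error of the relation, whatever the degree of its coefficients. As an application, multiplicatively independent rational functions on $A$ take values independent modulo $p$-th powers at all points of prime order $p$ outside a proper closed subset.
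\end{abstract}

\maketitle

\head{\S0. Introduction}\medskip

Let $A$ be an abelian variety of dimension $g$ over a number field $k$, and let $\cX\subset\mathbb{P}^N_{O_k}$ be a flat projective model of $A$. Choose sections $\omega_1,\dots,\omega_g$ of $\Omega^1_{\cX/O_k}$ that restrict to a basis of $H^0(A,\Omega^1_A)$. Let $\Zb$ be the ring of all algebraic integers and put $\Omega:=\Omega_{\Zb/O_k}$, a torsion $\Zb$-module. A point $t\in A(\overline{k})$ extends to a morphism $\mathrm{Spec}(\Zb)\to\cX$. For $\omega=\sum a_j\omega_j$ with $a_j\in\Zb$, we therefore have a linear form
\begin{equation}\tag{0.1}
t^*\omega=a_1\,t^*\omega_1+\dots+a_g\,t^*\omega_g\in\Omega .
\end{equation}
For torsion points $t$, these elements are the Hodge--Tate periods of $A$ at finite level, taken at all places at once (Fontaine [5]).

Write $h$ for the absolute logarithmic height and $h(\omega):=\max_j h(a_j)$. We measure how far $\xi\in\Omega$ is from zero by
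\[
\delta(\xi):=\inf\{h(a)\mid 0\neq a\in\Zb,\ a\xi=0\}.
\]
Let $E:=\End(A_{\overline{k}})$ and fix a Euclidean norm on $E\otimes\mathbb{R}$. If $\phi\in E$ kills $t$, then (0.1) vanishes, up to a fixed integer factor, on the forms pulled back by $\phi$. The problem is whether these are the only relations of small height. For complex periods the corresponding problem was solved by W\"ustholz [15], and quantitatively by Masser and W\"ustholz [9].

Our main result (Theorem 1.8) solves it for (0.1). For every torsion point $t$ and every $\omega$, there is $\phi\in E$ such that
\[
\phi(t)=0,\qquad \omega|_{\Lie(\ker\phi)}=0,\qquad \log^+\|\phi\|\leq c\,\big(h(\omega)+\delta(t^*\omega)+1\big),
\]
with $c$ independent of $t$ and $\omega$. The linear bound is best possible, as one sees by taking $E=\Z$, $t$ of order $n$, and $\omega=\omega_1$ or $n\omega_1$. The corollaries are a Manin--Mumford theorem for differential forms and a Kummer theory for the values of rational functions at torsion points.

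The closest earlier results known to us are Fontaine's local non-degeneracy theorems [5]. Together with Faltings' theorems [4], they handle coefficients $a_j$ in a fixed number field. The difficulty is to allow coefficients of unbounded degree, such as coordinates of $t$, and both corollaries need this. We view the polynomial of a Frobenius element as a difference equation for torsion points, an idea of Hrushovski [7] (see also Pink and Roessler [10]). Ramification and arithmetic derivations at a single prime were applied to the Manin--Mumford problem by Coleman [2] and Buium [1].

We do not know of a printed conjecture of Theorem 1.8. Our constant $c$ is not explicit. The theorem is global, and asserts nothing about the transcendence of periods at one place.

\head{\S1. Relations among the $t^*\omega_j$}\medskip

Let $T_l$ be the $l$-adic Tate module of $A$, let $T:=\prod_lT_l$, and identify $A_{\tors}$ with $(T\otimes\Q)/T$. Let $\Gamma_l$ be the image of $\Gal(\overline{k}/k)$ in $\mathrm{GL}(T_l)$, let $\mathcal{G}_l$ be its Zariski closure over $\Z_l$, and let $G_l$ be the generic fibre of $\mathcal{G}_l$.

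Replacing $k$ by a finite extension, or the $\omega_j$ by a fixed nonzero integer multiple, can only decrease $\delta(t^*\omega)$. So we are free to do both. We assume that all endomorphisms of $A$ are defined over $k$ and that $k$ is as in the next theorem.

\head{Theorem 1.1.} (Serre [12], [13]; see also [8]) After a finite extension of $k$, the image of $\Gal(\overline{k}/k)$ in $\mathrm{GL}(T)$ is $\prod_l\Gamma_l$ and every $G_l$ is connected. Moreover, for a set of good places $v$ of density one, a Frobenius element at $v$ generates a Zariski dense subgroup of a maximal torus of $G_l$ for every $l$ prime to $v$.

\head{Theorem 1.2.} (Faltings [4]; see [3, \S2]) Each $G_l$ is reductive. If $C_l$ is the commutant of $E$ in $\End(T_l)$, then $\Z_l[\Gamma_l]$ has finite index in $C_l$ for all $l$ and equals $C_l$ for all large $l$.

\head{Theorem 1.3.} (Wintenberger [14]) For all large $l$, the group scheme $\mathcal{G}_l$ is reductive over $\Z_l$, and $\Gamma_l$ contains the image of $\mathcal{G}_l^{sc}(\Z_l)$. Here $\mathcal{G}_l^{sc}$ is the simply connected cover of the derived group.

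\bigskip
Following [5, \S3], we make $t^*\omega$ additive in $t$. Choose a proper model of $A\times A$ on which the sum $m$ and the projections $p_1,p_2$ extend to morphisms to $\cX$. For a global form $\omega$ on $\cX$, the form $m^*\omega-p_1^*\omega-p_2^*\omega$ vanishes on the generic fibre, so it is killed by a fixed integer. The same argument applies to each element of a $\Z$-basis of $E$. Hence, after multiplying the $\omega_j$ by an integer, they lie in an $E$-stable $O_k$-lattice $W\subset H^0(A,\Omega_A^1)$ on which $\langle\omega,t\rangle:=t^*\omega$ is well defined and satisfies
\[
\langle\omega,t+t'\rangle=\langle\omega,t\rangle+\langle\omega,t'\rangle,\qquad
\langle\omega,\phi t\rangle=\langle\phi^*\omega,t\rangle,\qquad
\langle\omega,\sigma t\rangle=\sigma\langle\omega,t\rangle
\]
for $\phi\in E$ and $\sigma\in\Gal(\overline{k}/k)$.

Let $w$ be a finite place of $\overline{k}$ lying over a place $v$ of $k$ and a prime $p$, normalized by $|p|_w=1/p$. Let $\Omega_w$ be the localization of $\Omega$ at $w$, and let $\|\cdot\|_v$ be the norm on $W\otimes k_v$ defined by $W$. Passing to Tate modules gives a pairing
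\[
\theta_w:(W\otimes k_v)\times(T_p\otimes\Q)\longrightarrow T_p(\Omega_w)\otimes\Q .
\]

\head{Theorem 1.4.} (Fontaine [5]) The module $T_p(\Omega_w)$ is free of rank one over the completion of $\Zb$ at $w$, and $\Omega_w=(T_p(\Omega_w)\otimes\Q)/T_p(\Omega_w)$. Give $T_p(\Omega_w)\otimes\Q$ the norm whose unit ball is $T_p(\Omega_w)$. There is $\epsilon_v>0$ such that
\[
\sup_{x\in T_p}|\theta_w(\eta,x)|\geq\epsilon_v\|\eta\|_v\qquad\text{for all }\eta\in W\otimes k_v .
\]
For all but finitely many $v$, one can take $\epsilon_v=p^{-1/(p-1)}$.

\bigskip
The existence of $\epsilon_v$ is the injectivity of Fontaine's map. The value $p^{-1/(p-1)}$ is his bound for the cokernel of the integral Hodge--Tate map at an absolutely unramified place of good reduction [5, \S\S4--5].

We first find finitely many Galois elements that satisfy one polynomial equation and generate nearly all of $C:=\prod_lC_l$.

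\head{Lemma 1.5.} Put $b=4g^2$. There are $\sigma_1,\dots,\sigma_b\in\Gal(\overline{k}/k)$ and a monic squarefree $P\in\Z[X]$ with $P(0)\neq0$ such that:
\begin{enumerate}
\item[(i)] no quotient of two distinct roots of $P$ is a root of unity;
\item[(ii)] $P(\sigma_j)=0$ on $T$ for every $j$;
\item[(iii)] the words of length at most $b$ in the $\sigma_j$ span a $\widehat{\Z}$-submodule of finite index in $C$.
\end{enumerate}

\head{Proof.} Take places $v,v'$ as in Theorem 1.1, with different residue characteristics. Let $\pi_l\in\Gamma_l$ be a Frobenius element at $v$ if $v\nmid l$, and at $v'$ otherwise. Let $P$ be the product of the minimal polynomials of the Frobenius endomorphisms at $v$ and $v'$. Roots of different factors have different absolute values. The quotient of two roots of one factor is the value of a character of a torus at an element generating a dense subgroup, so it is a root of unity only if it is $1$. Thus $P$ is squarefree and satisfies (i).

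The $\Gamma_l$-conjugates of $\pi_l$ generate a Zariski dense subgroup of $G_l$, since its closure is normal and contains a maximal torus. By Theorem 1.2 they generate the algebra $C_l\otimes\Q$.

We claim that for large $l$ they also generate $C_l/lC_l$. Let $B$ be the subalgebra that they generate. For large $l$ the ring $\Z_l[\pi_l]$ is finite \'etale, so its unit group is a torus in $\mathrm{GL}(T_l)$ over $\Z_l$. The closure of $\pi_l^{\Z}$ is a subtorus $\mathcal{T}$, and it is a maximal torus of the reductive group $\mathcal{G}_l$. In particular $\mathcal{T}(\F_l)\subset\F_l[\pi_l]\subset B$.

By Theorem 1.3, the inverse image of $B^\times$ in $\mathcal{G}_l^{sc}(\F_l)$ is a normal subgroup. It contains the rational points of a maximal torus. For large $l$, the group $\mathcal{G}_l^{sc}(\F_l)$ is a product of quasi-simple groups, and this torus has a non-central point in each factor. So the normal subgroup is the whole group. By Lang's theorem, $\mathcal{G}_l(\F_l)$ is generated by $\mathcal{T}(\F_l)$ and the image of $\mathcal{G}_l^{sc}(\F_l)$. Hence $B$ contains the reduction of $\Gamma_l$, and the claim follows from Theorem 1.2.

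These algebras have dimension at most $b$. So for each $l$ we can choose $b$ conjugates of $\pi_l$ whose words of length at most $b$ span $C_l\otimes\Q$, and span $C_l/lC_l$ if $l$ is large. By Theorem 1.1 there is a Galois element $\sigma_j$ whose $l$-component is the $j$-th conjugate for every $l$. Then (ii) is clear, and (iii) follows from Nakayama's lemma.~$\square$

\bigskip
Next we make numbers of small height into a field. Fix a non-principal ultrafilter on the positive integers. ``Almost all $i$'' will mean all $i$ in some member of it. Fix real numbers $H_i\geq1$, and call a sequence of real numbers $O(H)$ if it is at most a constant times $H_i$ for almost all $i$.

In the ultrapower of $\Zb$, let $\cO$ be the subring of sequences of height $O(H)$, and let $\cK$ be its field of fractions. Put
\[
W_{\cK}:=W\otimes_{O_k}\cK,\qquad \cV:=\Omega^*\otimes_{\cO}\cK,
\]
where $\Omega^*$ is the ultrapower of $\Omega$. A sequence $(\xi_i)$ is zero in $\cV$ exactly when $\delta(\xi_i)=O(H)$. Each sequence $t=(t_i)$ of torsion points defines a $\cK$-linear map $\langle\,\cdot\,,t\rangle:W_{\cK}\to\cV$. Each sequence $\sigma$ of elements of $\Gal(\overline{k}/k)$ acts on $\cK$, and semilinearly on $W_{\cK}$ and $\cV$, with $\sigma\langle\omega,t\rangle=\langle\sigma\omega,\sigma t\rangle$. The next lemma says that we may conjugate the point without conjugating the coefficients.

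\head{Lemma 1.6.} Let $\sigma$ be one of $\sigma_1,\dots,\sigma_b$, let $t$ be a sequence of torsion points, and let $\omega\in W_{\cK}$. If $\langle\omega,t\rangle=0$ in $\cV$, then $\langle\omega,\sigma t\rangle=0$ in $\cV$.

\head{Proof.} By Lemma 1.5(ii) there is a $\cK$-linear map
\[
W_{\cK}\otimes_{\Z}\Z[X]/(P)\longrightarrow\cV,\qquad \eta\otimes X^j\longmapsto\langle\eta,\sigma^jt\rangle .
\]
Let $S$ be its kernel, and let $\sigma$ act on the source through $\cK$. Applying $\sigma$ to a relation $\sum_j\langle\eta_j,\sigma^jt\rangle=0$ gives $\sum_j\langle\sigma\eta_j,\sigma^{j+1}t\rangle=0$. Hence $X\sigma(S)\subset S$. Equality holds because $X$ is invertible.

Represent a basis of $S$ by sequences. For almost all $i$ they span a subspace $S_i$ of $(W\otimes_{O_k}\overline{k})\otimes\Z[X]/(P)$, of the same dimension as $S$, with $X\sigma(S_i)=S_i$. The subspace $S_i$ is defined over a number field, so it is fixed by $\sigma^n$ for some $n\geq1$ depending on $i$. Since $\sigma$ commutes with $X$, we get $X^nS_i=S_i$.

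The operator $X$ is semisimple, and by Lemma 1.5(i) its distinct eigenvalues have distinct $n$-th powers. So $X$ is a polynomial in $X^n$, and $XS_i=S_i$. It follows that $XS=S$. As $\omega\otimes1\in S$, we have $\omega\otimes X\in S$.~$\square$

\head{Lemma 1.7.} Let $t=(t_i)$ be a sequence of torsion points, let $I_i:=\{\phi\in E\mid\phi t_i=0\}$, and let $A[I_i]$ be the finite group of points killed by $I_i$. Let $R\subset W_{\cK}$ be the kernel of $\langle\,\cdot\,,t\rangle$. Then:
\begin{enumerate}
\item[(i)] $\langle R,t'\rangle=0$ for every sequence $t'$ with $t_i'\in A[I_i]$;
\item[(ii)] $R$ is spanned by sequences of elements of $W$ whose archimedean norms have logarithm $O(H)$.
\end{enumerate}

\head{Proof.} The algebra $E\otimes\Q$ is separable. So there are $x_j,y_j\in E$ and an integer $c_1>0$ with $\sum x_jy_j=c_1$ and $\sum zx_j\otimes y_j=\sum x_j\otimes y_jz$ for all $z\in E$. The map $zt_i\mapsto zt_i'$ is well defined on $Et_i$. Since $A_{\tors}$ is divisible, it extends to a group endomorphism $u$ of $A_{\tors}$. Then $\sum x_juy_j$ commutes with $E$, so it belongs to $C$, and it sends $t_i$ to $c_1t_i'$.

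By Lemma 1.5(iii), a fixed nonzero multiple of $t_i'$ is therefore a $\Z$-linear combination of the points $\tau t_i$, where $\tau$ runs through a fixed finite set of words in the $\sigma_j$. Let $\omega\in R$ have coefficients in $\cO$. By repeated use of Lemma 1.6, one nonzero element of $\cO$ kills all the $\langle\omega,\tau t\rangle$ in $\Omega^*$. It kills their integer combinations too, however large the integers are. This proves (i).

Each $A[I_i]$ is Galois stable and contains $t_i$. By (i), the space $R$ is thus stable under every sequence of Galois elements. Its reduced row echelon basis with respect to $\omega_1,\dots,\omega_g$ is then fixed by all such sequences, so the entries of this basis lie in $k$ for almost all $i$. They have height $O(H)$ because they belong to $\cK$. Clearing denominators in the fixed field $k$ gives (ii).~$\square$

\bigskip
It remains to pass from relations over $k$ to endomorphisms.

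\head{Theorem 1.8.} There is a constant $c$, depending only on $A$, $\cX$ and the $\omega_j$, with the following property. For every $t\in A_{\tors}$ and every $\omega=\sum a_j\omega_j$ with $a_j\in\Zb$, there is $\phi\in E$ such that $\phi(t)=0$, the form $\omega$ vanishes on $\Lie(\ker\phi)$, and
\[
\log^+\|\phi\|\leq c\,\big(h(\omega)+\delta(t^*\omega)+1\big).
\]

\head{Proof.} Suppose that the statement fails for $c=i$ at a pair $(t_i,\omega^{(i)})$, for every $i\geq1$. Take $H_i:=h(\omega^{(i)})+\delta(t_i^*\omega^{(i)})+1$. Then $\omega=(\omega^{(i)})$ lies in the space $R$ of Lemma 1.7. We will construct suitable endomorphisms $\phi_i$ with $\log^+\|\phi_i\|=O(H)$, which is a contradiction. All statements below hold for almost all $i$.

The left ideal $I_i$ is a lattice in $E\otimes\mathbb{R}$. Let $\lambda_{1,i}\leq\dots\leq\lambda_{r,i}$ be its successive minima, attained at independent vectors $\psi_{1,i},\dots,\psi_{r,i}$. Let $s$ be the number of indices $j$ with $\log\lambda_{j,i}=O(H)$, and let $J_i$ be the $\Q$-span of $\psi_{1,i},\dots,\psi_{s,i}$. If $s<r$, then
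\begin{equation}\tag{1.1}
H_i^{-1}\log\lambda_{s+1,i}\longrightarrow\infty
\end{equation}
along the ultrafilter. In that case $z\psi_{j,i}$ is a vector of $I_i$ shorter than $\lambda_{s+1,i}$ whenever $j\leq s$ and $z$ belongs to a fixed basis of $E$. So in all cases $J_i$ is a left ideal of $E\otimes\Q$. It is generated by an idempotent $e_i$.

The non-generators of $J_i$ lie in the zero set of a nonzero polynomial of degree at most $s$, namely a minor of the map $z\mapsto z\phi$. Hence $J_i$ has a generator $\phi_i=\sum_{j\leq s}n_j\psi_{j,i}$ with integers $0\leq n_j\leq s$. We have $\phi_i(t_i)=0$ and $\log^+\|\phi_i\|=O(H)$. Also
\[
\Lie(\ker\phi_i)=(1-e_i)\Lie(A).
\]
We must show that $\omega^{(i)}$ vanishes on this space. If $s=r$ the space is zero, so assume $s<r$.

Consider the non-degenerate form $\mathrm{Tr}(xy)$ on $E\otimes\Q$, with the trace taken on the first homology of $A$, and let $I_i^\vee$ be the lattice dual to $I_i$. By Mahler's transference theorem, $I_i^\vee$ contains $r-s$ independent vectors of norm $\ll1/\lambda_{s+1,i}$. Their pairings with $\psi_{1,i},\dots,\psi_{s,i}$ are integers of absolute value less than $1$, by (1.1). So they form a basis of $J_i^\perp$, and $J_i^\perp$ contains $1-e_i$. Let $\beta_i$ be one of these vectors. By Lemma 1.7(ii), it suffices to prove that $\beta_i^*\omega_i'=0$ whenever $\omega'=(\omega_i')\in R$ is a sequence in $W$ whose archimedean norms have logarithm $O(H)$.

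Since $I_i$ is a left ideal, $I_i\beta_i$ lies in the lattice dual to $E$. So there is a fixed integer $c_2>0$ such that $c_2\beta_ix$ defines a point of $A[I_i]$ for every $x\in T$. Apply Lemma 1.7(i) with $x$ running through a $\widehat{\Z}$-basis of $T$. We obtain nonzero $\alpha_i\in\Zb$, of height $O(H)$, that kill $\langle\omega_i',c_2\beta_ix\rangle$ for all $x\in T$. Put $\eta_i:=c_2\beta_i^*\omega_i'\in W\otimes k$. For each finite place $w\mid v\mid p$ and each $x\in T_p$, we have $|\alpha_i|_w\,|\theta_w(\eta_i,x)|\leq1$. Theorem 1.4 gives
\[
\|\eta_i\|_v\leq\epsilon_v^{-1}|\alpha_i|_w^{-1}.
\]

Outside a fixed finite set of places, $\|\eta_i\|_v$ is zero or an integral power of $p$, and $\epsilon_v\geq p^{-1/2}$. At those places the inequality implies $\|\eta_i\|_v\leq|\alpha_i|_w^{-2}$. Suppose that $\eta_i\neq0$. The product formula then gives
\[
-O(1)\leq\sum_v\frac{[k_v:\Q_v]}{[k:\Q]}\log\|\eta_i\|_v\leq 2h(\alpha_i)+O(H_i)-\log\lambda_{s+1,i},
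\]
where the sum runs over all places of $k$ and the last term comes from the archimedean ones. This contradicts (1.1). Hence $\eta_i=0$, as required.~$\square$

\bigskip
For the corollaries we use an elementary fact. A nonzero ideal $\mathfrak{a}$ in the integers of a number field $L$ has a generator in $\Zb$ of height at most $[L:\Q]^{-1}\log N\mathfrak{a}+1$. To see this, take a generator of a high power of $\mathfrak{a}$, balance its absolute values by Dirichlet's unit theorem, and extract a root. Applying this to denominators, we see that every torsion point of $A$ has homogeneous coordinates in $\Zb$ whose heights are bounded independently of the point. We evaluate sections of $\cO_{\cX}(d)$ on such coordinates. The values of a fixed section are algebraic integers of bounded height.

Let $\mu(t)$ be the least norm of a nonzero endomorphism that kills $t$. For a section $\eta$ of $\Omega^1_{\cX/O_k}(d)$, the pull-back $t^*\eta$ is an element of $\Omega$ defined up to a unit of $\Zb$, so $\delta(t^*\eta)$ makes sense.

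\head{Corollary 1.9.} Let $\eta\in H^0(\cX,\Omega^1_{\cX/O_k}(d))$ with $d\geq0$. There is a constant $c$ such that
\[
\log\mu(t)\leq c\,\big(\delta(t^*\eta)+1\big)
\]
for every torsion point $t$ that is not a zero of $\eta|_A$. In particular, those of these points with $t^*\eta=0$ lie in finitely many proper algebraic subgroups of $A$.

\head{Proof.} The $\omega_j$ trivialize $\Omega^1_A$. So a fixed nonzero integer multiple of $\eta$ equals $\sum s_j\omega_j$ with $s_j\in H^0(\cX,\cO_{\cX}(d))$. The form $\omega=\sum s_j(t)\omega_j$ is nonzero, has bounded height, and satisfies $\delta(t^*\omega)\leq\delta(t^*\eta)$. The endomorphism given by Theorem 1.8 is nonzero because $\omega\neq0$.~$\square$

\bigskip
For example, let $\eta=G\,dF-F\,dG$, where $F$ and $G$ are homogeneous polynomials of the same degree over $O_k$. Then $t^*\eta=0$ whenever $F(t)=0$, and we recover the key assertion of Raynaud's theorem [11] for the hypersurface $F=0$. Corollary 1.9 does not require $\eta$ to be integrable.

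\head{Corollary 1.10.} Let $f_1,\dots,f_m\in k(A)^\times$ be multiplicatively independent modulo constants. There is a proper closed subset $Y\subset A$ such that, for every prime $p$ and every point $t\notin Y$ of order $p$, the values $f_1(t),\dots,f_m(t)$ are linearly independent in
\[
(L\otimes\Q_p)^\times/(L\otimes\Q_p)^{\times p},\qquad L:=k(A[p]).
\]
In particular, their $p$-th roots generate an extension of $L$ of degree $p^m$.

\head{Proof.} Write $f_j=F_j/G_j$ with $F_j,G_j$ homogeneous of degree $d$ over $O_k$. We may discard the zeros of the $F_j$ and $G_j$, and the points of order $p$ for finitely many $p$. So we may assume that $p$ is unramified in $k$, that $A$ has good reduction above $p$, and that $L$ contains a primitive $p$-th root of unity $\zeta$.

Let $w\mid p$ be a place of $L$ with uniformizer $\varpi$. For $n\in\Z$ and a unit $u$ of $L_w$, put
\[
D(\varpi^nu):=n\,\frac{1-\zeta}{\varpi}\,d\varpi+(1-\zeta)\frac{du}{u}.
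\]
Taken over all $w\mid p$, this defines a homomorphism $D$ from $(L\otimes\Q_p)^\times$ to the $p$-primary part of $\Omega_{O_L/O_k}$. It satisfies $\alpha D(\alpha)=(1-\zeta)\,d\alpha$ for integral $\alpha$. By Fontaine's ramification bound [6], the different of $L/k$ divides $p(1-\zeta)$ at the places above $p$. So $(1-\zeta)D$ vanishes on $p$-th powers.

Put $a_j=F_j(t)$ and $b_j=G_j(t)$. At each place, $a_j/b_j$ or its inverse is integral. Hence, in the $p$-primary part of $\Omega$,
\[
a_jb_j\,D(f_j(t))=(1-\zeta)(b_j\,da_j-a_j\,db_j).
\]
As in the previous proof, there are a fixed integer $c_3>0$ and fixed sections $s_{jl}$ of $\cO_{\cX}(2d)$ with $c_3(G_j\,dF_j-F_j\,dG_j)=\sum_ls_{jl}\omega_l$. Pulling back along $t$ gives
\[
c_3(b_j\,da_j-a_j\,db_j)=\sum_l s_{jl}(t)\,\langle\omega_l,t\rangle .
\]

Call $t$ exceptional if $\prod f_j(t)^{e_j}$ is a $p$-th power in $L\otimes\Q_p$ for some integers $e_j$, not all divisible by $p$. For such a point, the preceding identities give
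\[
\sum_{j,l}(1-\zeta)^2\Big(\prod_{j'\neq j}a_{j'}b_{j'}\Big)s_{jl}(t)\,\langle\omega_l,e_jt\rangle=0 .
\]
This holds in $\Omega$, since every term is killed by $p$. It is a relation at the torsion point $(e_1t,\dots,e_mt)$ of $A^m$. Its coefficients have bounded height, and they are proportional to those of the covector $\big((df_j/f_j)(t)\big)_j$.

Theorem 1.8 for $A^m$ now gives an endomorphism $\phi$ in a fixed finite set. Let $B$ be the identity component of $\ker\phi$. For large $p$ we have $(e_1t,\dots,e_mt)\in B$, and
\begin{equation}\tag{1.2}
\sum_j\frac{\partial_{x_j}f_j}{f_j}(t)=0\qquad\text{for all }(x_1,\dots,x_m)\in\Lie(B),
\end{equation}
where $\partial_x$ is the invariant vector field attached to $x\in\Lie(A)$.

Suppose that the exceptional points are Zariski dense. Then one $B$ serves for a dense set of them, and (1.2) holds identically on $A$. Let $Z$ be a geometric component of the divisor of some $f_j$, and put $n_j:=\mathrm{ord}_Z(f_j)$. Since the left side of (1.2) has no pole along $Z$, the vector field $\sum n_j\partial_{x_j}$ is tangent to $Z$. So the image $B_Z$ of $B$ under $(y_j)\mapsto\sum n_jy_j$ is a proper abelian subvariety of $A$. It contains $(\sum n_je_j)t$.

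By the independence of the $f_j$, the matrix $(\mathrm{ord}_Zf_j)_{Z,j}$ has rank $m$, and so does its reduction modulo every large $p$. Hence $\sum n_je_j$ is prime to $p$ for some $Z$, and then $t\in B_Z$. There are only finitely many $Z$, so this contradicts the density.~$\square$

\head{Question.} Can the bound in Theorem 1.8 be replaced by $c(g)\big(h(\omega)+\delta(t^*\omega)\big)+c'$, where $c(g)$ depends only on the dimension and $c'$ is explicit?

\end{document}
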